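\documentclass{llncs}

\usepackage{amssymb,amsmath}

\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\H{\mathcal{H}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\hj{\hat{\jmath}}
\newcommand{\e}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\pr}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[1]{\left\langle#1\right\rangle}

\title{The Complexity of Iterated Convex Hulls and Depth-Free Generalization
Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study the smallest symmetric convex class that contains a given class of
functions and is stable under $f\mapsto\max(f,0)$. It contains the
norm-constrained ReLU networks of every width and depth built on the class.
We prove that its Gaussian and Rademacher complexities exceed those of the
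base class by at most a numerical factor. In particular, ReLU networks whose
weight matrices have a bounded product of Frobenius norms have Rademacher
complexity of order $n^{-1/2}$ at every depth. This removes the square root
of the depth from the bound of Golowich, Rakhlin and Shamir. Depth-free
bounds also hold for S-shaped activations with unrestricted biases and, up to
a factor $\sqrt{\log n}$, for arbitrary $1$-Lipschitz activations chosen
separately at each unit. We deduce generalization and entropy bounds that
involve only the base class.
\end{abstract}

\section{Introduction}
Methods that combine simple functions are usually analyzed by bounding the
complexity of the combinations in terms of the base class. For voting methods
this works because a convex hull has the same Gaussian and Rademacher
averages as the class that generates it \cite{kp02}. Bousquet, Koltchinskii
and Panchenko \cite{bkp02} localized this principle and derived from it bounds
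on the generalization error and on the entropy of convex hulls.

A neural network with bounded weights belongs to an \emph{iterated} convex
hull: one takes the symmetric convex hull, composes with an activation
function, and repeats. Each of these steps is well understood, but the
contraction inequality for symmetric classes loses a factor $2$. The
resulting bounds for networks of depth $D$ contain a factor $2^D$
\cite{bm02,kp02,nts15}. Golowich, Rakhlin and Shamir \cite{grs20} reduced it
to $\sqrt{D}$ for positively homogeneous activations. They also obtained
bounds free of $D$, under a further condition on the spectral norms, at the
slower rate $n^{-1/4}$ in the sample size. The factor $\sqrt D$ remains in the
path-norm bounds of \cite{bk19,gbrg24}. Sellke \cite{sel24} gave a refinement
that is free of $D$ in many cases, though not in the worst case. To our
knowledge it has remained open whether a bound on the weights alone gives the
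rate $n^{-1/2}$ uniformly in the depth.

We show that it does for ReLU networks, over an arbitrary base class. The
hull iterated any number of times has at most five times the Gaussian
complexity of the base class. The proof does not proceed layer by layer. We
add to the Gaussian process a multiple of a norm that decreases whenever the
activation changes its argument, and we examine the last operation in the
computation of the maximizer. With high probability this operation is neither
an average nor an activation, so the maximizer lies in the base class. The
observation that nonlinear layers use up norm already plays a role in
\cite{grs20,sel24}.

The same method covers biases and other activations. It yields margin bounds,
fast rates for function learning, and entropy estimates, none of which depend
on the depth or the width.

\section{Gaussian Complexity of Iterated Hulls}\label{sec:main}
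Let $\mu$ be a probability measure, $\H=L_2(\mu)$, and let $W$ be an isonormal
process on $\H$. For $\F\subset\H$ put
\[
\ell(\F)=\sup_{F\subset\F\ \mathrm{finite}}\e{\max_{f\in F}\abs{W(f)}},
\qquad \rho(\F)=\sup_{f\in\F}\norm{f}\,.
\]
Then $\rho(\F)\le\sqrt{\pi/2}\,\ell(\F)$, and $\ell$ is unchanged by taking
closures. When $\mu$ is the empirical measure $P_n$ of points
$X_1,\dots,X_n$, we can take $W(f)=n^{-1/2}\sum_i g_if(X_i)$ with independent
standard normal $g_i$. With independent random signs $\eps_i$ we then have
(\cite{lt91}, (4.8))
\begin{equation}\label{eq:rad}
R_n(\F):=\mathbb{E}_\eps\sup_{f\in\F}
\Big|\frac1n\sum_{i=1}^n\eps_if(X_i)\Big|
\le\sqrt{\frac{\pi}{2n}}\,\ell(\F)\,.
\end{equation}
The letter $K$ denotes a numerical constant that may change from line to
line.

By a \emph{contraction} we mean a $1$-Lipschitz function $\sigma:\R\to\R$
with $\sigma(0)=0$. Given a set $\Sigma$ of contractions, the \emph{iterated
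hull} $\D_\Sigma(\F)$ is the smallest symmetric convex class that contains
$\F$ and is stable under $f\mapsto\sigma\circ f$ for all $\sigma\in\Sigma$.
We write $\D(\F)$ when $\Sigma$ consists of the ReLU function
$u_+=\max(u,0)$, and we put $u_-=(-u)_+$. A unit may combine the outputs of
any earlier units, so skip connections are allowed. The class $\D(\F)$ is also
stable under leaky ReLU functions, which are averages of $u$ and $u_+$.

The proofs use the following notion. Given a set of inputs in a vector space
and a set of operations, a \emph{computation} is a finite sequence in which
each term is an input, a convex combination of earlier terms, or the result of
an operation applied to an earlier term. We fix one such derivation for each
term. Any finite subset of the smallest convex set that contains the inputs
and is stable under the operations appears in a single computation. By keeping
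only first occurrences, we may assume that the terms are distinct.

\subsection{Main Result}
For $f\in\H$ let $N(f)=\norm{f_+}+\norm{f_-}$. This is a norm, and
$N(f)\le\sqrt2\norm{f}$.

\begin{theorem}\label{th:main}
For every finite $F\subset\D(\F)$ there is a finite $F_0\subset\F$ such that,
for every $\lambda>0$, with probability at least $1-2e^{-\lambda^2/2}$,
\begin{equation}\label{eq:path}
\max_{f\in F}\big(\abs{W(f)}+\lambda N(f)\big)\le
\max_{f\in F_0}\big(\abs{W(f)}+\lambda N(f)\big)\,.
\end{equation}
Consequently
\[
\ell(\D(\F))\le\ell(\F)+3\rho(\F)\le5\,\ell(\F)\,.
\]
\end{theorem}

We need a one-sided deviation bound for a direction that depends on the
maximizer of a Gaussian process. It is a discrete relative of the change of
variables formula for monotone shifts of a Gaussian measure \cite{uz00}.

\begin{lemma}\label{le:shift}
Let $z_1,\dots,z_m$ be distinct points of a real Hilbert space with isonormal
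process $W$, let $c_1,\dots,c_m\in\R$, and let $\hj$ be the almost surely
unique maximizer of $W(z_j)+c_j$. Let $J\subset\{1,\dots,m\}$ and let
$v_j$, $j\in J$, be vectors with $\norm{v_j}\le a$ and
\begin{equation}\label{eq:mono}
\inner{z_j-z_k,v_j-v_k}\le0\quad\mbox{for all } j,k\in J\,.
\end{equation}
Then for all $\kappa,\lambda>0$,
\[
\e{e^{\kappa W(v_{\hj})}\,;\ \hj\in J}\le e^{\kappa^2a^2/2},\qquad
\pr{\hj\in J,\ W(v_{\hj})\ge\lambda}\le e^{-\lambda^2/(2a^2)}\,.
\]
\end{lemma}
\begin{proof}
On the span of the $z_j$ and $v_j$ we can write $W(h)=\inner{\xi,h}$, where
$\xi$ has the standard Gaussian law $\gamma$. Up to a null set, $\hj=j$ means
that $\xi$ belongs to
\[
C_j=\{x:\ \inner{x,z_j}+c_j>\inner{x,z_k}+c_k\ \mbox{ for all }k\ne j\}\,.
\]
The translates $C_j-\kappa v_j$, $j\in J$, are disjoint. Indeed, if $j\neq k$,
$x\in C_j$, $y\in C_k$ and $x-\kappa v_j=y-\kappa v_k$, then adding the two
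defining inequalities gives
\[
0<\inner{x-y,z_j-z_k}=\kappa\inner{v_j-v_k,z_j-z_k}\,,
\]
contrary to (\ref{eq:mono}). Therefore
\[
1\ge\sum_{j\in J}\gamma(C_j-\kappa v_j)
=\sum_{j\in J}\int_{C_j}
e^{\kappa\inner{x,v_j}-\kappa^2\norm{v_j}^2/2}\,d\gamma(x)\,.
\]
This gives the first bound. The second follows from Markov's inequality with
$\kappa=\lambda/a^2$.\qed
\end{proof}

\begin{proof}[of Theorem \ref{th:main}]
Take $\F\cup-\F$ as the set of inputs, with the two operations
$f\mapsto\max(f,0)$ and $f\mapsto\min(f,0)$. Negation exchanges these
operations, so the convex set that they generate is symmetric and equals
$\D(\F)$. Choose a computation $z_1,\dots,z_m$ with distinct terms that
contains $F\cup-F$. Let $F_0\subset\F$ consist of its inputs, up to sign. Put
\[
V(f)=W(f)+\lambda N(f)\,,
\]
and let $\hj$ be the almost surely unique maximizer of $V(z_j)$. If $z_{\hj}$
is an input, then (\ref{eq:path}) holds. Since $V$ is convex on the span of
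the terms, $z_{\hj}$ is not a convex combination of earlier terms. It remains
to consider the two operations.

Let $J$ be the set of indices derived by the first operation. For $j\in J$ we
have $z_j=(y_j)_+$, where $y_j$ is an earlier term. As $y_j\ne z_j$, we can
define the unit vector
\[
v_j=\frac{(y_j)_-}{\norm{(y_j)_-}}\,.
\]
We have $z_j-y_j=(y_j)_-$ and $N(z_j)-N(y_j)=-\norm{(y_j)_-}$, so that
\[
V(z_j)-V(y_j)=\norm{(y_j)_-}\big(W(v_j)-\lambda\big)\,.
\]
Hence $\hj\in J$ implies $W(v_{\hj})\ge\lambda$. For $j\in J$ the functions
$z_j$ and $v_j$ are nonnegative and have disjoint supports. Thus for
$j,k\in J$,
\[
\inner{z_j-z_k,v_j-v_k}=-\inner{z_j,v_k}-\inner{z_k,v_j}\le0\,.
\]
Lemma \ref{le:shift} with $c_j=\lambda N(z_j)$ gives
$\pr{\hj\in J}\le e^{-\lambda^2/2}$. The second operation is treated in the
same way, with $v_j=-(y_j)_+/\norm{(y_j)_+}$. This proves (\ref{eq:path}).

Let $\Delta=\max_F\abs{W}-\max_{F_0}\abs{W}$. By (\ref{eq:path}),
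$\pr{\Delta>\sqrt2\rho(\F)\lambda}\le2e^{-\lambda^2/2}$ for all $\lambda>0$.
With $\lambda_0=\sqrt{2\log2}$ we obtain
\[
\e{\Delta}\le\sqrt2\rho(\F)\int_0^\infty\min(1,2e^{-\lambda^2/2})\,d\lambda
\le\sqrt2\,(\lambda_0+\lambda_0^{-1})\rho(\F)\le3\rho(\F)\,.
\]
Finally, $1+3\sqrt{\pi/2}<5$.\qed
\end{proof}

The factor $5$ cannot be replaced by $1$, as the class $\F=\{(1,-1)\}$ on two
points shows. A corresponding comparison holds for Rademacher averages, which
can be much smaller than Gaussian ones.

\begin{corollary}\label{co:rad}
For every class $\F$ and every sample, $R_n(\D(\F))\le KR_n(\F)$.
\end{corollary}
\begin{proof}
Identify functions with vectors in $\R^n$, and put $T=\F\cup-\F$ and
$\beta=nR_n(\F)$. The theorem of Bednorz and Lata{\l}a \cite{bl14} states that
$T\subset T_1+T_2$ for some sets with
\[
\sup_{t\in T_1}\sum_i\abs{t_i}\le K\beta,\qquad
\mathbb{E}\sup_{t\in T_2}\sum_ig_it_i\le K\beta\,.
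\]
We may assume $T_2\subset T-T_1$. By Khintchine's inequality the points of
$T_2$ then have Euclidean norm at most $K\beta$, and so
$\mathbb{E}\sup_{T_2}\abs{\sum_ig_it_i}\le K\beta$. Theorem \ref{th:main} and
(\ref{eq:rad}) give $nR_n(\D(T_2))\le K\beta$. The set of vectors within
$\ell_1$ distance $K\beta$ of $\D(T_2)$ contains $T$, and it is convex,
symmetric and stable under positive parts. It therefore contains $\D(T)$.\qed
\end{proof}

\subsection{Examples}
Consider the networks
\begin{equation}\label{eq:net}
x\mapsto A_D\big(A_{D-1}(\cdots(A_1x)_+\cdots)\big)_+
\end{equation}
on $\R^d$, where the $A_k$ are matrices of arbitrary compatible sizes and
$A_D$ has one row. We begin with a constraint on the Frobenius norms.

\begin{example}\label{ex:frob}
Let $\mathcal{N}$ be the class of all networks (\ref{eq:net}), of all depths
and widths, with $\prod_k\norm{A_k}_F\le M$. If
$B^2=n^{-1}\sum_i\abs{X_i}^2$, then
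\[
\frac{MB}{3\sqrt n}\le R_n(\mathcal{N})\le\frac{6MB}{\sqrt n}\,.
\]
The lower bound holds for each fixed depth.
\end{example}
\begin{proof}
Let $\F=\{\inner{w,\cdot}:\abs{w}\le1\}$, so that $\ell(\F)\le B$ and
$\rho(\F)\le B$. Let $p^{(1)}$ be the vector of Euclidean norms of the rows of
$A_1$, and put $p^{(k+1)}=\abs{A_{k+1}}p^{(k)}$, with absolute values taken
entrywise. By induction, the $i$-th unit of layer $k$ computes a function in
$p^{(k)}_i\D(\F)$, both before and after the activation. The Cauchy--Schwarz
inequality gives $\abs{p^{(D)}}\le\prod_k\norm{A_k}_F$. Thus
$\mathcal{N}\subset M\D(\F)$, and the upper bound follows from Theorem
\ref{th:main} and (\ref{eq:rad}).

For each $D\ge2$ the class contains the functions $Mf_+$, $f\in\F$. Since
$f=f_+-(-f)_+$, its complexity is at least $MR_n(\F)/2$. The
Khintchine--Kahane inequality gives $R_n(\F)\ge B/\sqrt{2n}$, which also
settles the case $D=1$.\qed
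\end{proof}

The bound of \cite{grs20} for this class at depth $D$ is of order
$MB\sqrt{D/n}$. The next example is bounded there by a quantity of order
$M\sqrt{(D+\log d)/n}$.

\begin{example}\label{ex:l1}
Let $X_i\in[-1,1]^d$, and let $\mathcal{N}$ be the class of all networks
(\ref{eq:net}) in which the rows of $A_k$ have $\ell_1$ norm at most $M_k$,
with $\prod_kM_k\le M$. Then
\[
R_n(\mathcal{N})\le KM\sqrt{\frac{\log(2d)}{n}}\,.
\]
\end{example}
\begin{proof}
We have $\mathcal{N}\subset M\D(\F)$, where $\F$ consists of the $d$
coordinate functions, and $\ell(\F)\le\sqrt{2\log(2d)}$.\qed
\end{proof}

\section{Generalization Error Bounds}

\subsection{Results}
We first extend the complexity bound to other activations. Call a contraction
\emph{S-shaped} if it is nondecreasing, convex to the left of some point of
$[-\infty,\infty]$, and concave to its right. After subtracting the value at
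$0$, the ReLU, leaky ReLU, softplus, logistic, hyperbolic tangent and hard
sigmoid functions are all S-shaped.

\begin{theorem}\label{th:gen}
Let $\F$ be a class of functions with values in $[-b,b]$.
\begin{enumerate}
\item[(i)] If $\Sigma$ is the set of all S-shaped contractions, then
\[
\ell(\D_\Sigma(\F))\le\ell(\F)+Kb\,.
\]
\item[(ii)] If $\Sigma$ is the set of all contractions and $\mu=P_n$, then
\[
\ell(\D_\Sigma(\F))\le\ell(\F)+Kb\sqrt{\log(2n)}\,.
\]
\end{enumerate}
\end{theorem}

Both sets $\Sigma$ are stable under
$\sigma\mapsto\sigma(\cdot+\beta)-\sigma(\beta)$. Consider a network in which
each unit computes $\sigma(\beta+\sum_kw_kh_k)$, where the $h_k$ are earlier
units or elements of $\F$, $\sum_k\abs{w_k}\le1$, and $\sigma\in\Sigma$ and
$\beta\in\R$ are arbitrary. By induction, each unit is an element of
$\D_\Sigma(\F)$ plus a constant. So the theorem places no restriction on the
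hidden biases, and the activation of each unit may be learned from the data.
We do not know whether the logarithm in (ii) is necessary.

Now let $(X_i,Y_i)$, $i\le n$, be i.i.d.\ with law $P$, where $n\ge2$. Let
$\G$ be a class of functions with values in $[-1,1]$, and assume the usual
measurability conditions. Let $\ell_n(\G)$ be the supremum of $\ell(\G)$ over
all empirical measures on $n$ points. Put
\[
L=\ell_n(\G)+1\quad\mbox{in case (i)},\qquad
L=\ell_n(\G)+\sqrt{\log(2n)}\quad\mbox{in case (ii)}.
\]

\begin{corollary}\label{co:gen}
Let $t\ge1$.
\begin{enumerate}
\item[(a)] If $Y_i\in\{-1,1\}$ and $\gamma>0$, then with probability at least
$1-e^{-t}$, for all $f\in\D_\Sigma(\G)$,
\[
P\big(Yf(X)\le0\big)\le P_n\big(Yf(X)\le\gamma\big)
+\frac{KL}{\gamma\sqrt n}+\sqrt{\frac{t}{2n}}\,.
\]
\item[(b)] If $Y_i=g_0(X_i)$ with $g_0\in\D_\Sigma(\G)$, then with probability
at least $1-e^{-t}$ every $\hat g\in\D_\Sigma(\G)$ that interpolates the data
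satisfies
\[
P(\hat g-g_0)^2\le K\,\frac{L^2\log^3n+t}{n}\,.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
The functions of $\D_\Sigma(\G)$ take values in $[-1,1]$. By Theorem
\ref{th:gen} and (\ref{eq:rad}), $R_n(\D_\Sigma(\G))\le KL/\sqrt n$ for every
sample. For an arbitrary class, the margin inequality \cite{kp02,bm02} is (a)
with the middle term replaced by $K\gamma^{-1}\mathbb{E}R_n$. For an arbitrary
class with values in $[-1,1]$, Theorem 1 of \cite{sst10} bounds the squared
risk of all interpolants by $K(r^2\log^3n+t/n)$ with probability at least
$1-e^{-t}$, where $r$ is the supremum of $R_n$ over all samples. This gives
(b).\qed
\end{proof}

If $\G$ is a class of indicators of VC dimension $V\ge1$, then
$\ell_n(\G)\le K\sqrt V$. In case (i), networks of any depth over $\G$
therefore satisfy the bound $K\gamma^{-1}\sqrt{V/n}$ proved in \cite{kp02} for
a single vote. (For a single vote, sharper margin bounds have since been
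found; see \cite{hog26}.) For ReLU networks, Corollary \ref{co:rad} gives (a)
with the middle term $K\gamma^{-1}\mathbb{E}R_n(\G)$, and $\G$ need not be
bounded. For the class of Example \ref{ex:frob} this term is
$KM(\mathbb{E}\abs{X}^2)^{1/2}/(\gamma\sqrt n)$, as for linear classifiers.

\subsection{Additional Proofs}
This section proves Theorem \ref{th:gen}. Both sets $\Sigma$ are stable under
$\sigma\mapsto\sigma(b\,\cdot)/b$, so we assume $b=1$. We use the following
remark twice. If $\E$ is a class of functions with values in $[-1,1]$ and
$\D_\Sigma(\F)$ lies in the uniform closure of $\E+\R$, then
\begin{equation}\label{eq:const}
\ell(\D_\Sigma(\F))\le\ell(\E)+2\,.
\end{equation}
Indeed, the additive constants can be taken in $[-2,2]$, and
$\mathbb{E}\abs{W(1)}\le1$.

\begin{proof}[of Theorem \ref{th:gen} (i)]
We record a lower and an upper bound along with each function. Work in
$\H\oplus\R^2$, with the isonormal process
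\[
\widetilde W(f,l,r)=W(f)+\zeta_1l+\zeta_2r\,,
\]
where $\zeta_1,\zeta_2$ are standard normal and independent of each other and
of $W$. The inputs are $(\pm f,-1,1)$, $f\in\F$. The operations are
\[
(f,l,r)\mapsto(\max(f,s),s,r),\qquad(f,l,r)\mapsto(\min(f,s),l,s),
\qquad l\le s\le r\,.
\]
Every term of a computation satisfies $-1\le l\le f\le r\le1$. The isometry
$(f,l,r)\mapsto(-f,-r,-l)$ exchanges the two operations. Hence the set $\E$ of
first components of terms is convex and symmetric.

Let $\sigma$ be S-shaped. Its derivative is unimodal with values in $[0,1]$,
so the sets $\{\sigma'>t\}$ are intervals up to null sets. Approximating
$\sigma'$ by averages of their indicators, we see that on bounded sets
$\sigma$ is a uniform limit of convex combinations of the maps
$u\mapsto\int_0^u1_I$, where $I$ is an interval. For a term $(f,l,r)$ and
$\beta\in\R$, such a map applied to $f+\beta$ differs by a constant from
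$\min(\max(f,s),s')$ for some $l\le s\le s'\le r$. So the uniform closure of
$\E+\R$ is stable under $\sigma$, and (\ref{eq:const}) applies.

Fix a computation $z_j=(f_j,l_j,r_j)$ with distinct terms. Put
\[
V(f,l,r)=\widetilde W(f,l,r)+\lambda(r-l)\,,
\]
and let $\hj$ maximize $V(z_j)$. Since $V$ is linear, $z_{\hj}$ is almost
surely not a convex combination of earlier terms. Let $J$ be the set of
indices derived by the first operation. For $j\in J$, the term $z_j$ comes
from an earlier term $(h,l,r_j)$, with $\delta=l_j-l>0$. Put
\[
u_j=\frac{(l_j-h)_+}{\delta},\qquad m_j=\int u_j\,d\mu,\qquad
v_j=(u_j,-m_j,0)\,.
\]
Then $0\le u_j\le1$, $\norm{v_j}\le\sqrt2$, and $u_j(f_j-l_j)=0$. For
$j,k\in J$,
\begin{eqnarray*}
\inner{z_j-z_k,v_j-v_k}
&=&\int(u_j-u_k)\big((f_j-l_j)-(f_k-l_k)\big)\,d\mu\\
&=&-\int u_j(f_k-l_k)\,d\mu-\int u_k(f_j-l_j)\,d\mu\ \le\ 0\,.
\end{eqnarray*}
Moreover,
\[
V(z_j)-V(h,l,r_j)=\delta\big(W(u_j)+\zeta_1-\lambda\big)
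=\delta\big(\widetilde W(v_j)+(1+m_j)\zeta_1-\lambda\big)\,.
\]
If $\hj\in J$, it follows that $\widetilde W(v_{\hj})\ge\lambda/2$ or
$\zeta_1\ge\lambda/4$. By Lemma \ref{le:shift},
$\pr{\hj\in J}\le e^{-\lambda^2/16}+e^{-\lambda^2/32}$. The same bound holds
for the second operation, by symmetry.

Thus $z_{\hj}$ is an input with probability at least $1-4e^{-\lambda^2/32}$.
On this event,
\[
\max_jW(f_j)\le\max_{z_j\ \mathrm{input}}W(f_j)
+2\big(\abs{\zeta_1}+\abs{\zeta_2}+\lambda\big)\,.
\]
Integrating the tail and using the symmetry of $\E$, we get
$\ell(\E)\le\ell(\F)+K$.\qed
\end{proof}

For activations that are not monotone we need a deviation form of the
Sudakov--Fernique inequality. Its proof uses the continuous motion in twice
the dimension known from work on the Kneser--Poulsen conjecture \cite{bc02}.

\begin{lemma}\label{le:sf}
Let $y_j,y_j'\in\H$ and $c_j\in\R$, $j\le m$. Suppose that
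$\norm{y_j'-y_k'}\le\norm{y_j-y_k}$ and $\norm{y_j'-y_j}\le\delta$ for all
$j,k$, where $\delta>0$. Then for all $\lambda>0$,
\[
\pr{\max_j\big(W(y_j')+c_j\big)\ge\max_j\big(W(y_j)+c_j\big)+\lambda\delta}
\le e^{-2\lambda^2/\pi^2}\,.
\]
\end{lemma}
\begin{proof}
We may assume that the $y_j$ are distinct, keeping the largest $c_j$ among
equal points. Put $s_j=(y_j'+y_j)/2$ and $d_j=(y_j'-y_j)/2$. The first
hypothesis says that $\inner{s_j-s_k,d_j-d_k}\le0$. In $\H\oplus\H$, with an
isonormal process extending $W$, consider
\[
z_j(\theta)=(s_j-d_j\cos\theta,\ d_j\sin\theta),\qquad0\le\theta\le\pi\,.
\]
This path goes from $(y_j,0)$ to $(y_j',0)$ with speed
$\norm{\dot z_j}\le\delta/2$. For $0<\theta<\pi$ the points $z_j(\theta)$ are
distinct, and
\[
\inner{z_j-z_k,\dot z_j-\dot z_k}=\inner{s_j-s_k,d_j-d_k}\sin\theta\le0\,.
\]
The function $M(\theta)=\max_j(W(z_j(\theta))+c_j)$ is Lipschitz. For each
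$\theta\in(0,\pi)$ its derivative is almost surely $W(\dot z_{\hj}(\theta))$,
where $\hj$ is the maximizer at $\theta$. By Jensen's inequality and Lemma
\ref{le:shift},
\[
\e{e^{\kappa(M(\pi)-M(0))}}\le\frac1\pi\int_0^\pi
\e{e^{\kappa\pi M'(\theta)}}d\theta\le e^{\kappa^2\pi^2\delta^2/8}\,.
\]
Markov's inequality finishes the proof.\qed
\end{proof}

\begin{proof}[of Theorem \ref{th:gen} (ii)]
\emph{Step 1: reduction to folds.} A \emph{fold of size $\delta$} is a map
\[
\chi_{s,\delta}(u)=u-2\min\big((u-s)_+,\delta\big)
\]
or its mirror image $u\mapsto-\chi_{s,\delta}(-u)$. It is $1$-Lipschitz, has
slope $-1$ on one segment of length $\delta$, and moves no point by more than
$2\delta$. Call it \emph{admissible} for a compact interval $I$ if that
segment lies in $I$ and the fold maps $I$ into a subinterval $I'\subset I$
with $\abs{I'}\le\abs{I}-\delta$.

Let $\varphi$ be piecewise linear on $I=[l,r]$ with slopes $\pm1$. We claim
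that, up to a sign and an additive constant, $\varphi$ is a composition of
successively admissible folds. The argument is the one used for folding a
strip of paper \cite{ark04}, by induction on the number of maximal linear
pieces. One piece is the trivial case. Otherwise let $[s,s+\delta]$ be a
shortest piece, so that its neighbors have length at least $\delta$. If it is
the last piece, then $\chi_{s,\delta}$ maps $I$ into $[l,s]$ and
$\varphi=\varphi\circ\chi_{s,\delta}$. The case of the first piece is the
mirror image of this one. If it is an interior piece, then $\chi_{s,\delta}$
maps $I$ into $[l,r-2\delta]$ and $\varphi=\varphi_1\circ\chi_{s,\delta}$,
where $\varphi_1(u)=\varphi(u)$ for $u\le s$ and
$\varphi_1(u)=\varphi(u+2\delta)$ for $u\ge s$. In each case the outer
function has fewer pieces on the new interval, which proves the claim.

Consider triples $(f,I,c)$, where $I$ is represented by its endpoints. The
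inputs are $(\pm f,[-1,1],0)$, $f\in\F$. The operations are
\[
(f,I,c)\mapsto(\chi\circ f,I',c+\delta)\,,
\]
where $\chi$ is a fold of size $\delta$ admissible for $I$. By induction,
every term of a computation has $f$ taking values in $I\subset[-1,1]$, and
$c+\abs{I}\le2$. The set $\E$ of first components is convex and symmetric.
Every $1$-Lipschitz function on $I$ is a uniform limit of piecewise linear
functions with slopes $\pm1$. By the claim, the uniform closure of $\E+\R$ is
stable under all contractions, so (\ref{eq:const}) applies.

\emph{Step 2: reduction to finitely many folds.} Put $\theta=n^{-1/2}$. For a
fold $\chi=\chi_{s,\delta}$ used in a computation, let $s'$ be $s$ rounded
down and $\delta'$ be $\delta$ rounded up to a multiple of $\theta^2=1/n$.
Replace $\chi$ by
\[
\tilde\chi=(1-p)\,\mathrm{id}+p\,\chi_{s',\delta'},\qquad p=\delta/\delta'\,,
\]
and treat mirror images in the same way. The rounded folds belong to a set
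$\Phi$ with at most $12n^2$ elements. The replacement turns each term
$(f,I,c)$ into a pair $(\tilde f,c)$. These pairs appear in a computation with
inputs $(\pm f,0)$ and operations $(h,c)\mapsto(\chi'\circ h,c+\delta')$, where
$\chi'\in\Phi$ has size $\delta'$. The second component is unchanged because
$p\delta'=\delta$. We show by induction that
\begin{equation}\label{eq:err}
\norm{f-\tilde f}_\infty\le4\theta+6\theta c\le16\theta\,.
\end{equation}
The first inequality is preserved by convex combinations, so consider a fold.

If $\delta\ge\theta$, then
$\norm{\chi-\tilde\chi}_\infty\le6\theta^2\le6\theta\delta$. As $\chi$ is
$1$-Lipschitz, the error grows by at most $6\theta\delta$.

If $\delta<\theta$, put $\psi=\mathrm{id}-\chi$ and
$\tilde\psi=\mathrm{id}-\tilde\chi$. Both functions are nondecreasing, vanish
to the left of $s'$, and equal $2\delta$ to the right of $s'+2\theta$. When
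$x-y\ge2\theta$ we have $y\le s'$ or $x\ge s'+2\theta$, and hence
\[
0\le\psi(x)-\tilde\psi(y)\le2\delta\le x-y\,.
\]
This gives $\abs{\chi(x)-\tilde\chi(y)}\le\abs{x-y}$, and the case
$y-x\ge2\theta$ is the same. When $\abs{x-y}<2\theta$ we have
$\abs{\chi(x)-\tilde\chi(y)}\le4\theta$. So the new error is at most the larger
of the old error and $4\theta$. This proves (\ref{eq:err}).

\emph{Step 3: the last operation.} Let $(h_j,c_j)$ be the terms of the new
computation. Put $M=\max_j(W(h_j)-\lambda c_j)$ and consider the first index
attaining this maximum. By linearity, that term is not a convex combination of
earlier ones. If it is derived by a fold $\chi'\in\Phi$ of size $\delta'$,
then
\[
\max_j\big(W(\chi'\circ h_j)-\lambda c_j\big)\ge M+\lambda\delta'\,.
\]
By Lemma \ref{le:sf} with displacement $2\delta'$, this has probability at
most $e^{-\lambda^2/(2\pi^2)}$ for each $\chi'$. So, with probability at least
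$1-12n^2e^{-\lambda^2/(2\pi^2)}$, the maximum is attained at an input. Then
every $\tilde f$ from Step 2, having $c\le2$, satisfies
\[
W(\tilde f)\le\max_{h_j\ \mathrm{input}}W(h_j)+2\lambda\,.
\]
By (\ref{eq:err}), $\abs{W(f)-W(\tilde f)}\le16\,n^{-1}\sum_i\abs{g_i}$, which
has expectation at most $16$. Integrating the tail gives
$\ell(\E)\le\ell(\F)+K\sqrt{\log(2n)}$.\qed
\end{proof}

\section{Entropy of Iterated Hulls}

\subsection{Relating Entropy With Gaussian Complexity}
Let $H(\F,\eps)$ be the logarithm of the least number of closed balls of
radius $\eps$, centered in $\F$, that cover $\F$. Let $\F^\eps$ be a maximal
subset of $\F$ whose points are more than $\eps$ apart. Sudakov's minoration
(\cite{lt91}, Theorem 3.18) states that $\eps H^{1/2}(\F,\eps)\le K\ell(\F)$.
As in \cite{bkp02}, passing to a separated subset lets us treat classes with
$\ell(\F)=\infty$ as well.

\begin{lemma}\label{le:ent}
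For every totally bounded $\F$ and every $\eps>0$,
\[
H^{1/2}(\D(\F),2\eps)\le K\,\frac{\ell(\F^\eps)}{\eps}\,.
\]
\end{lemma}
\begin{proof}
The set of functions within distance $\eps$ of $\D(\F^\eps)$ contains $\F$,
and it is convex, symmetric and stable under positive parts. So it contains
$\D(\F)$, and $H(\D(\F),2\eps)\le H(\D(\F^\eps),\eps)$. Apply Sudakov's
minoration to $\D(\F^\eps)$, and then Theorem \ref{th:main}.\qed
\end{proof}

For functions with values in $[-b,b]$, the same proof applies to S-shaped
activations, with $\ell(\F^\eps)+b$ in place of $\ell(\F^\eps)$.

\subsection{Applications}
\begin{example}
Suppose that $\rho(\F)\le1$ and $H(\F,\eps)\le\eps^{-V}$ for all $\eps>0$.
Then for $0<\eps<1/2$, with a constant $K_V$ depending only on $V$,
\[
H(\D(\F),\eps)\le K_V\cdot
\begin{cases}
\eps^{-2}&\mbox{if }0<V<2,\\
\eps^{-2}\log^2\eps^{-1}&\mbox{if }V=2,\\
\eps^{-V}&\mbox{if }V>2.
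\end{cases}
\]
\end{example}
\begin{proof}
We have $H(\F^\eps,u)\le H(\F,\max(u,\eps)/2)$. Dudley's entropy bound
(\cite{lt91}, Theorem 11.17) gives
\[
\ell(\F^\eps)\le K+K_V\int_0^2\max(u,\eps)^{-V/2}\,du\,.
\]
In the three cases this is of order $1$, $\log\eps^{-1}$ and $\eps^{1-V/2}$.
Lemma \ref{le:ent} completes the proof.\qed
\end{proof}

For $V\ge2$ these orders are already attained by a single convex hull
\cite{ckp99,gao01}, so iterating the hull does not increase the worst-case
entropy. For $V<2$ the sharp order for a single hull is
$\eps^{-2}\log^{1-2/V}\eps^{-1}$ \cite{ckp99}, and our bound exceeds it by a
power of the logarithm. We do not know whether this gap can be closed, nor
whether the continuity modulus of $W$ on $\D(\F)$ tends to zero whenever it
does so on $\F$.

\end{document}
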